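\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Res}{\operatorname{Res}}
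\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title{A Verlinde formula for the Hodge numbers of $\SL_n$ conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bundles of conformal blocks of a modular functor underlie complex variations of Hodge structure. We compute their Hodge numbers for $\SL_n$, for every $n$, every level, every Galois conjugate and every genus. Previously the answer was known for $n=2$ at odd level. For $n\ge 3$, the extension of the known genus $0$ computations to the modular functor rested on a conjecture. Our formula is a sum over the solutions of an explicit system of polynomial equations, which deforms Gepner's presentation of the fusion ring. It yields a level-rank duality for Hodge numbers, and a description of the solutions as local systems on a punctured torus.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

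Let $\sV$ be the modular functor of $\SL_n$ at level $\ell$, or one of its Galois conjugates. It provides local systems $\sV_g(\lambda_1,\ldots,\lambda_d)$ on moduli spaces of pointed curves, and their ranks are given by Verlinde's formula \cite{Ver88}. The ranks are the same for all conjugates, but the conjugates are usually not unitary. In \cite{God24} Godfard shows that these local systems underlie complex variations of Hodge structure, compatibly with the gluing of curves and in an essentially unique way. So each Verlinde number is a sum of Hodge numbers, and the problem is to compute them.

For $n=2$ and $\ell$ odd this is done in \emph{loc.~cit.} The result refines the computation of the signatures of the invariant hermitian forms, studied by Deroin and March\'e in \cite{DM22} and \cite{Mar23}. For arbitrary $n$, Belkale, Fakhruddin and Mukhopadhyay \cite{BFM23} construct a motivic theory in genus $0$ and give a procedure to compute its Hodge numbers. Godfard conjectures that their braided functor is the one underlying $\sV$, and explains that their computation would then extend to all genera.

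In this note we solve the problem for $\SL_n$, unconditionally and by a closed formula. Set $r=n+\ell$. The choice of conjugate determines a reduced fraction $\theta=s/r\in(0,1)$. At the level of ranks, the fusion ring is the ring of functions on the pairs of polynomials $\sum_{i\le n}e_i(-z)^i$ and $\sum_{j\le \ell}g_jz^j$, with $e_0=g_0=e_n=1$, whose product has no terms in degrees $1,\ldots,r-1$ (\cite{Gep91}, \cite{Wit95}). Verlinde's formula is then a sum of powers of a Jacobian (\cite{Int91}). Our main Theorem~\ref{thm:main} says that \emph{the Hodge polynomials, in a variable $t$, are obtained in the same way from the equations}
\begin{equation}\label{eq:bilinear}
\sum_{i+j=N}(-1)^i\,t^{\,i\lfloor N\theta\rfloor}\,e_i\,g_j=0,\qquad 0<N<r .
\end{equation}

The proof needs no geometric model of $\sV$. Certain four-point blocks are hypergeometric, so their Hodge types at the boundary are dictated by their local monodromies. We show that these blocks suffice to determine all the Hodge numbers. The outcome is the Pieri rule of Theorem~\ref{thm:pieri}. In it a weight is a configuration of $n$ points on a circle, tensoring with a fundamental representation moves some of the points by the angle $\theta$, and \emph{the Hodge degree is half the number of times one point overtakes another}. We then pass from this rule to the equations \eqref{eq:bilinear}, and compute the trace form by residues.

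There are two further consequences. The Hodge numbers satisfy a level-rank duality, see Theorem~\ref{thm:levelrank}. The solutions of \eqref{eq:bilinear} are rank $n$ local systems on a punctured torus subject to a condition along two slopes, see Theorem~\ref{thm:torus}. This gives a reciprocity between $s$ and $-s^{-1}$ modulo $r$, and contains as a limiting case the relation with two-bridge knots found in \cite{Mar23} and \cite{MY25}. We do not treat the other simple groups, and we do not prove Godfard's conjecture itself.

\section{Hodge structures on conformal blocks}\label{sec:setup}

Throughout, $2\le n<r$ are integers and $\ell=r-n$. We write $\{x\}$ for the fractional part of $x$.

\subsection{The $\SL_n$ modular functors}\label{ss:functor}
For $I\subset\{1,\ldots,n\}$ let $\one_I\in\Z^n$ be its indicator vector. We abbreviate $\one_i=\one_{\{i\}}$ and $\one=(1,\ldots,1)$. Set
\[
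\sA=\{m\in\Z^n:\ m_1>m_2>\cdots>m_n>m_1-r\},\qquad \Lambda=\sA/\Z\one .
\]
Writing $m=\lambda+\rho$ with $\rho=(n-1,\ldots,1,0)$ identifies $\Lambda$ with the set of dominant weights $\lambda$ of level at most $\ell$. We use both notations. The fundamental weight $\omega_k$ corresponds to $\rho+\one_{\{1,\ldots,k\}}$, and $\omega_0=\omega_n=0$. For $m\in\sA$, the vector $m+\one_I$ lies in $\sA$ if and only if its entries are distinct modulo $r$.

Let $\sC$ be a Galois conjugate of the modular category of $\SL_n$ at level $\ell$, and let $\sV$ be its modular functor \cite[Chapters~3 and~5]{BK01}. The simple objects are indexed by $\Lambda$, and $\lambda^\dagger$ denotes the dual of $\lambda$. We use the following standard properties.

\begin{fact}\label{fact:cat}
\begin{itemize}
\item[1)] The object $m\otimes\omega_k$ is the direct sum of the $m+\one_I\in\sA$ with $|I|=k$.
\item[2)] The object $\ell\omega_1$ is invertible of order $n$, with inverse $\ell\omega_{n-1}$.
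\item[3)] There is an integer $\tilde s$ prime to $2nr$ with the following property. Put
\[
h_m=\frac{\tilde s}{2r}\big(\|m\|^2-\|\rho\|^2\big),\qquad \|m\|^2=\sum_i m_i^2-\frac1n\Big(\sum_i m_i\Big)^2 .
\]
When two points of $\C$ coloured by $m,m'$ collide, the residue of the connection on the summand in which they fuse to $m''$ is $h_{m''}-h_m-h_{m'}$ modulo $\Z$, and the local monodromy is scalar on this summand.
\end{itemize}
\end{fact}

Property 3) expresses the double braiding through the twists. We use it to fix the sign of $\tilde s$, which otherwise depends on orientation conventions. Let $0<s<r$ be congruent to $\tilde s$ modulo $r$, and set
\[
\theta=s/r,\qquad b(N)=\lfloor N\theta\rfloor .
\]
Every $s$ prime to $r$ occurs.

\subsection{The Hodge ring}\label{ss:ring}
We recall the results of Godfard on which we rely.

\begin{thm}[\cite{God24}]\label{thm:godfard}
The local systems $\sV_g(\lambda_1,\ldots,\lambda_d)$, viewed on the compact moduli stacks of twisted nodal curves, underlie polarizable complex variations of Hodge structure $\bigoplus E^{p,q}$, with $p,q\in\Q$, for which the gluing, vacuum and permutation isomorphisms preserve the Hodge structures. Such a system is unique up to a \emph{shift}, that is, up to adding $\sum_i\delta(\lambda_i)$ to the bidegrees, for a function $\delta\colon\Lambda\to\Q^2$ with $\delta(0)=0$.
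\end{thm}

Each variation is pure, so we only record $p$, and we only shift $p$. We set
\[
P_g(\lambda_1,\ldots,\lambda_d)=\sum_p\operatorname{rank}(E^{p,q})\,t^p\ \in\Z[t^{\Q}].
\]
For $d=0$ we write $P_g$. It is not affected by shifts.

\begin{defn}
The \emph{Hodge ring} of $\sV$ is the free $\Z[t^\Q]$-module with basis $[\lambda]$, $\lambda\in\Lambda$, and with product
\[
[\lambda][\mu]=\sum_{\nu}\frac{P_0(\lambda,\mu,\nu^\dagger)}{P_0(\nu,\nu^\dagger)}\,[\nu].
\]
We denote by $\varepsilon$ the coefficient of the unit $[0]$, and put $\Omega=\sum_\lambda[\lambda][\lambda^\dagger]/\varepsilon([\lambda][\lambda^\dagger])$.
\end{defn}

The denominators are powers of $t$. As explained in \cite{God24}, gluing implies that the Hodge ring is a commutative Frobenius algebra, and that
\begin{equation}\label{eq:tqft}
P_g(\lambda_1,\ldots,\lambda_d)=\varepsilon\big([\lambda_1]\cdots[\lambda_d]\,\Omega^g\big).
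\end{equation}
The structure constants have non-negative coefficients, and specialize at $t=1$ to the fusion multiplicities. A shift by $\delta$ multiplies the coefficient of $[\nu]$ in $[\lambda][\mu]$ by $t^{\delta(\lambda)+\delta(\mu)-\delta(\nu)}$.

\section{Verlinde formula}\label{sec:formula}

Let $e_1,\ldots,e_{n-1}$ be variables, with $e_k$ of weight $k$, and put $e_0=e_n=1$. We define $G_N\in\Z[t][e_1,\ldots,e_{n-1}]$ by $G_N=0$ for $N<0$, $G_0=1$, and
\begin{equation}\label{eq:G}
G_N=\sum_{k=1}^n(-1)^{k-1}\,t^{\,k\,b(N)}\,e_k\,G_{N-k}\qquad (N\ge1).
\end{equation}
So the equations \eqref{eq:bilinear} say that $g_j=G_j$ for $j\le\ell$ and that $G_{\ell+1}=\cdots=G_{r-1}=0$. We set
\[
\Jac=\det\Big(\frac{\partial G_{\ell+i}}{\partial e_j}\Big)_{1\le i,j\le n-1},\qquad
\kappa=\sum_{N=1}^{r-1}\min(N,n)\,b(N).
\]

\begin{thm}[Main Theorem]\label{thm:main}
After a suitable shift, the following holds.
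\begin{itemize}
\item[1)] The module $R=\bigoplus_\lambda\Z[t^{\pm1/2}]\,[\lambda]$ is a subring of the Hodge ring, and there is an isomorphism
\[
\Z[t^{\pm1/2}][e_1,\ldots,e_{n-1}]\big/(G_{\ell+1},\ldots,G_{r-1})\ \xrightarrow{\ \sim\ }\ R
\]
which sends $e_k$ to a power of $t^{1/2}$ times $[\omega_k]$.
\item[2)] Under this isomorphism, $\Omega=(-1)^{(n-1)(n-2)/2}\;t^{-\kappa}\,G_\ell\cdot\Jac$.
\item[3)] For transcendental $t\in\C$, the equations $G_{\ell+1}=\cdots=G_{r-1}=0$ define a set $Z\subset\C^{n-1}$ of $\binom{r-1}{n-1}$ reduced points, and
\[
P_g(\lambda_1,\ldots,\lambda_d)=\sum_{x\in Z}[\lambda_1](x)\cdots[\lambda_d](x)\ \Omega(x)^{g-1}.
\]
\end{itemize}
\end{thm}

The proof is given in Section~\ref{sec:proof}.

\begin{rmks}
\begin{itemize}
\item[1)] The polynomials in the $e_k$ representing the $[\lambda]$ are computed by the rule of Theorem~\ref{thm:pieri}, see Corollary~\ref{cor:triangular}. For $t=1$ they are the Schur polynomials, the $G_N$ are the complete symmetric polynomials, and one recovers \cite{Gep91} and \cite{Int91}.
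\item[2)] For $n=2$ the $G_N$ are, up to powers of $t$, characteristic polynomials of tridiagonal matrices. For $r$ odd, part 1) is then the presentation in \cite{God24}, up to normalization.
\end{itemize}
\end{rmks}

\section{Local monodromy and Hodge type}\label{sec:local}

\subsection{Hypergeometric variations}
Let $\V$ be a polarizable complex variation of Hodge structure of rank $d$ on $U=\Pb^1\setminus\{0,1,\infty\}$, with local monodromies of finite order. It extends over the punctures on a ramified cover, and the local monodromy acts on the limit fibre preserving its Hodge decomposition. In particular, the eigenline of a simple eigenvalue has a well-defined Hodge degree $p$.

We assume that the residues are $\alpha_1,\ldots,\alpha_d$ at $0$ and $-\beta_1,\ldots,-\beta_d$ at $\infty$, where the $2d$ classes $\alpha_i,\beta_j\in\Q/\Z$ are pairwise distinct. We also assume that the residues at $1$ are $0,\ldots,0,\gamma$ with $0<\gamma<1$. Let $p(\alpha_i)$, $p(\beta_j)$ and $p(\gamma)$ be the Hodge degrees of the corresponding eigenlines.

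The next lemma is a form of the rule for hypergeometric Hodge numbers which was conjectured in \cite{CG11} and proved by Fedorov \cite{Fed18} on the basis of \cite{DS13}. We give a direct proof of the version we need.

\begin{lem}\label{lem:zigzag}
There is a step function $\Phi$ on $\R/\Z$ whose only jumps are $-1$ at each $\alpha_i$ and $+1$ at each $\beta_j$, and which satisfies
\[
p(\alpha_i)=\Phi(\alpha_i+0),\qquad \int_0^1\Phi(c)\,dc=p(\gamma)+1-\gamma .
\]
\end{lem}

\begin{proof}
Let $c\in\Q$ be different from all $\alpha_i,\beta_j$ modulo $\Z$. Let $\V_c$ be the tensor product of $\V$ with the unitary connection $(\sO,d-c\,dz/z)$. Its residues are $\alpha_i-c$ at $0$ and $c-\beta_j$ at $\infty$. So it has no local invariants at these two points, and its invariants at $1$ have dimension $d-1$. Let $\jmath\colon U\to\Pb^1$ be the inclusion. Then $H^0$ and $H^2$ of $\jmath_*\V_c$ vanish, and its Euler characteristic is $-d+(d-1)=-1$. Thus $H^1(\Pb^1,\jmath_*\V_c)$ is a line. We define $\Phi(c)$ to be its Hodge degree.

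Let $E_c$ be the Deligne extension of $\V_c$ with residues in $[0,1)$, and let $E^p_c$ be the graded pieces of its Hodge filtration. The Hodge to de Rham spectral sequence of its logarithmic de Rham complex degenerates at $E_1$, and the quotient $H^1(U,\V_c)/H^1(\Pb^1,\jmath_*\V_c)$ is the space of local invariants at $1$ with Hodge degrees raised by one (\cite[Sections~2 and~13]{Zuc79}). As the sheaf of logarithmic forms is $\sO(1)$, the Hodge polynomial of $H^1(U,\V_c)$ is
\[
\sum_p\big(t^{p+1}\chi(E_c^p(1))-t^p\chi(E^p_c)\big)=(t-1)\sum_p\chi(E^p_c)\,t^p+\sum_p\operatorname{rank}(E^p_c)\,t^{p+1}.
\]
Removing the contribution of the invariants at $1$, we obtain
\begin{equation}\label{eq:RR}
t^{\Phi(c)}=(t-1)\sum_p\chi(E_c^p)\,t^p+t^{p(\gamma)+1}.
\end{equation}

Choose on the ramified cover near $0$ an equivariant frame adapted to the Hodge filtration. It yields a frame $v_1,\ldots,v_d$ of $\V\otimes\sO$ near $0$, adapted to the filtration, such that $E_c$ is spanned by the $z^{-\lfloor\alpha_i-c\rfloor}v_i$. There is a similar frame at $\infty$. So the $\chi(E_c^p)$ only change when $c$ crosses one of the $\alpha_i$ or $\beta_j$. When $c$ increases through $\alpha_i$, the number $\chi(E^p_c)$ drops by one for $p=p(\alpha_i)$, and the others stay the same. The right hand side of \eqref{eq:RR} then changes by $t^p-t^{p+1}$. It is a monomial before and after, so $\Phi$ passes from $p+1$ to $p$. In the same way $\Phi$ passes from $p(\beta_j)$ to $p(\beta_j)+1$ at $\beta_j$.

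Finally, we differentiate \eqref{eq:RR} at $t=1$. The degree of $E_c$ is minus the sum of its residues, so
\[
\Phi(c)=\chi(E_c)+p(\gamma)+1=d-\sum_i\{\alpha_i-c\}-\sum_j\{c-\beta_j\}-\gamma+p(\gamma)+1 .
\]
Each of the $2d$ fractional parts has mean $1/2$. This gives the integral.
\end{proof}

\subsection{Crossing numbers}
For $u\in\Z$ put $\xi(u)=1$ if $0<\{u\theta\}<\theta$, and $\xi(u)=0$ otherwise. Then
\begin{equation}\label{eq:xi}
\xi(1-u)=\xi(u)\ \text{ for all }u,\qquad \xi(u)=b(u)-b(u-1)\ \text{ if }r\nmid u .
\end{equation}

\begin{defn}
For $m,m+\one_I\in\sA$ the \emph{crossing number} is
\[
\cro(m,I)=\sum_{i\in I,\ j\notin I}\xi(m_j-m_i).
\]
\end{defn}

So if the points $\theta m_i\in\R/\Z$ with $i\in I$ move forward by $\theta$, then $\cro(m,I)$ counts how often they pass over the remaining points. If $m$, $m+\one_i$ and $m+\one_K$ lie in $\sA$ and $i\in K$, the first identity in \eqref{eq:xi} gives
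\begin{equation}\label{eq:cross}
\cro(m,\{i\})+\cro(m+\one_i,K\setminus i)=\cro(m,K)+2\sum_{j\in K}\xi(m_j-m_i).
\end{equation}

By Fact~\ref{fact:cat} 1), the coefficient of $[m+\one_I]$ in $[m][\omega_{|I|}]$ is a monomial $t^{p(m,I)}$. We put
\[
c(m,I)=p(m,I)-\tfrac12\cro(m,I).
\]

\begin{prop}\label{prop:cocycle}
For $1\le k\le n-1$ there is a constant $c_k\in\Q$ such that
\[
c(m,\{i\})+c(m+\one_i,K\setminus i)=c(m,K)+c_k
\]
whenever $|K|=k+1$, $i\in K$, and $m$, $m+\one_i$, $m+\one_K$ lie in $\sA$.
\end{prop}

\begin{proof}
We consider the variation on $U$ given by the four-point block with colour $m$ at $0$, colour $\omega_1$ at the moving point $z$, colour $\omega_k$ at $1$, and colour $(m+\one_K)^\dagger$ at $\infty$. By gluing and Fact~\ref{fact:cat} 1), its limit fibres decompose as follows.
\begin{itemize}
\item[--] At $0$ there is one line for each $i$ in $K_0=\{i\in K:\ m+\one_i\in\sA\}$.
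\item[--] At $\infty$ there is one line for each $j$ in $K_\infty=\{j\in K:\ m+\one_{K\setminus j}\in\sA\}$.
\item[--] At $1$ there is a line on which $\omega_1$ and $\omega_k$ fuse to $\omega_{k+1}$. On its complement, which may be zero, they fuse to $\omega_1+\omega_k$.
\end{itemize}
After subtracting a common constant from all Hodge degrees, the line indexed by $i\in K_0$ has degree $p(m,\{i\})+p(m+\one_i,K\setminus i)$. The line at $1$ has degree $p(m,K)+p_k$, where $t^{p_k}$ is the coefficient of $[\omega_{k+1}]$ in $[\omega_1][\omega_k]$.

We compute the residues by Fact~\ref{fact:cat} 3). Put $\tilde\theta=\tilde s/r$ and $w=\tilde\theta\big(n-1+\frac1n\sum_i(m_i-\rho_i)\big)$. The residues at $0$ are $\tilde\theta m_i-w$, and those at $\infty$ are $-\tilde\theta m_j+w+\tilde\theta k/n$. At $1$ the residue is $\tilde\theta(1-k/n)$ on the complement, and $\tilde\theta(1-k/n)-\tilde\theta(k+1)$ on the line. We tensor with the unitary connection
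\[
d+w\,\frac{dz}{z}-\tilde\theta\Big(1-\frac kn\Big)\frac{dz}{z-1},
\]
which does not change Hodge degrees. Modulo $\Z$ we then have
\[
\alpha_i=\theta m_i\ \ (i\in K_0),\qquad \beta_j=\theta(m_j-1)\ \ (j\in K_\infty),\qquad \gamma=\{-(k+1)\theta\}.
\]
Here $\gamma\ne0$, as $k+1\le n<r$.

Since $m+\one_K\in\sA$, an index $i\in K$ is missing from $K_0$ if and only if $m_i+1\equiv m_j$ modulo $r$ for some $j\in K$. Likewise $j\in K$ is missing from $K_\infty$ if and only if this congruence holds for some $i\in K$. Thus the $\alpha_i$ and $\beta_j$ are pairwise distinct, and they are exactly the endpoints of the arcs $(\theta m_j-\theta,\theta m_j)$, $j\in K$, which are not shared by two arcs. So Lemma~\ref{lem:zigzag} applies, and comparing jumps gives
\[
\Phi(x)=C+\#\{j\in K:\ x\in(\theta m_j-\theta,\ \theta m_j)\}
\]
for a constant $C$. The mean of this function is $C+(k+1)\theta$. For $i\in K_0$ no arc starts at $\alpha_i$. The lemma therefore yields
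\begin{align*}
p(m,\{i\})+p(m+\one_i,K\setminus i)&=C+\sum_{j\in K}\xi(m_j-m_i),\\
p(m,K)+p_k&=C+b(k+1).
\end{align*}
We subtract and use \eqref{eq:cross}. This proves the proposition with $c_k=p_k-b(k+1)$.
\end{proof}

\subsection{The Pieri rule}
The following theorem plays for the modular functor the role of the genus $0$ computation of \cite{BFM23}.

\begin{thm}\label{thm:pieri}
After a suitable shift, there are elements $e_k\in t^\Q\cdot[\omega_k]$, with $e_0=e_n=1$, such that for all $m\in\sA$
\[
e_k\cdot[m]=\sum_{|I|=k,\ m+\one_I\in\sA}t^{\cro(m,I)/2}\,[m+\one_I].
\]
\end{thm}

\begin{proof}
We order $\sA$ coordinatewise. We first show that if $m<m'$ in $\sA$, there is an $i$ with $m+\one_i\in\sA$ and $m+\one_i\le m'$. Take any $i$ with $m_i<m'_i$. If $m+\one_i\notin\sA$, then $m_{i-1}=m_i+1$, where $m_0$ stands for $m_n+r$. Hence $m'_{i-1}>m'_i\ge m_{i-1}$, and we may replace $i$ by $i-1$, counted cyclically. As $r>n$, this process stops.

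So $m$ and $m'$ are joined by an increasing path of unit steps in $\sA$. The sum of the $c(\cdot,\{i\})$ along such a path only depends on $m$ and $m'$. Indeed, suppose that two paths begin with different steps $i$ and $j$. Then $m+\one_i+\one_j$ lies in $\sA$ and is $\le m'$. The two ways around this square give the same sum by Proposition~\ref{prop:cocycle} for $k=1$, and we conclude by induction on the length.

Any two elements of $\sA$ have a common lower bound. Thus there is a function $f\colon\sA\to\Q$ with $c(m,\{i\})=f(m+\one_i)-f(m)$. By Proposition~\ref{prop:cocycle} and induction on $|I|$, there are constants $c'_k$ such that
\begin{equation}\label{eq:cobound}
c(m,I)=f(m+\one_I)-f(m)+c'_{|I|}.
\end{equation}
For $|I|=n$ the left hand side is $0$, so $f(m+\one)-f(m)$ is constant. We subtract from $f$ an affine function of $\sum_i m_i$, which only changes the $c'_k$. In this way we may assume that $f$ descends to $\Lambda$ and that $f(\rho)=0$.

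The shift by $f$ adds $f(m)+f(\omega_k)-f(m+\one_I)$ to $p(m,I)$, where $k=|I|$. By \eqref{eq:cobound}, after this shift $c(m,I)$ is a constant $c''_k$, and $c''_0=c''_n=0$. We put $e_k=t^{-c''_k}[\omega_k]$.
\end{proof}

We fix this shift from now on. For $\lambda\in\Lambda$ put $|\lambda|=\sum_i(\lambda_i-\lambda_n)$.

\begin{cor}\label{cor:triangular}
The module $R$ is the $\Z[t^{\pm1/2}]$-algebra generated by $e_1,\ldots,e_{n-1}$, and $[\lambda]$ is a polynomial of weight at most $|\lambda|$ in the $e_k$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:pieri}, $R$ is stable under the $e_k$. Let $\lambda\neq0$, normalized by $\lambda_n=0$, have $k$ non-zero rows. Then $e_k[\lambda-\omega_k]$ is a power of $t^{1/2}$ times $[\lambda]$, plus a combination of other $[\mu]$. Each of them satisfies $|\mu|<|\lambda|$, or else $|\mu|=|\lambda|$ and $\mu$ is smaller than $\lambda$ in the dominance order. We conclude by induction.
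\end{proof}

\section{Proof of the main Theorem}\label{sec:proof}

We write $a=t^{1/2}$.

\subsection{The relations}
For $0\le N\le\ell$ we define
\[
g_N=a^{\varphi(N)}\,[N\omega_1]\in R,\qquad \varphi(N)=\sum_{i=1}^N\big(b(i)+b(i+n-1)\big),
\]
and we put $g_N=0$ for all other $N$.

\begin{prop}\label{prop:relations}
The elements $e_k,g_N\in R$ satisfy \eqref{eq:bilinear}.
\end{prop}

\begin{proof}
For $0\le N\le\ell+1$ and $0\le k\le n-1$, let $H_{N,k}$ be the basis element whose vector $m$ has the entry $N+n-1$ together with the entries $\{0,\ldots,n-1\}\setminus\{n-1-k\}$. This is the hook $(N,1^k)$. We put $H_{N,k}=0$ if these $n$ integers are not distinct modulo $r$. This happens exactly when $N=0$ and $k\ge1$, or when $N=\ell+1$ and $k\le n-2$. We also put $H_{N,-1}=H_{N,n}=0$.

We apply Theorem~\ref{thm:pieri} to $H_{N,0}=[N\omega_1]$, whose entries are $N+n-1$ and $0,\ldots,n-2$. Among $0,\ldots,n-2$, the entries which move form a top segment. Let $\sigma_k$ be the number of crossings of the top segment of length $k$ with the rest of $\{0,\ldots,n-2\}$. So $\sigma_0=\sigma_{n-1}=0$, and we set $\sigma_{-1}=\sigma_n=0$. There are two terms, according to whether the entry $N+n-1$ stays or moves. By \eqref{eq:xi}, the crossings involving this entry contribute $\sum_{u=N+1}^{N+k}\xi(u)$ in the first case and $\sum_{u=N+k+1}^{N+n}\xi(u)$ in the second. In the non-zero terms $0<u<r$, so both sums telescope. For $0\le N\le\ell$ and $0\le k\le n$ we obtain
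\begin{equation}\label{eq:hook}
e_kH_{N,0}=a^{\sigma_k+b(N+k)-b(N)}H_{N,k}+a^{\sigma_{k-1}+b(N+n)-b(N+k)}H_{N+1,k-1}.
\end{equation}

Fix $0<M<r$ and expand $\sum_k(-1)^kt^{k\,b(M)}e_kg_{M-k}$ by \eqref{eq:hook}. Only the $H_{N,k}$ with $N+k=M$ occur, and the non-zero ones have $1\le N\le\ell$ and $0\le k\le n-1$. Each of them occurs twice with opposite signs, namely in $e_kg_N$ and in $e_{k+1}g_{N-1}$. The two exponents of $a$ are
\[
(2k+1)b(M)+\sigma_k+\varphi(N)-b(N)\quad\text{and}\quad(2k+1)b(M)+\sigma_k+\varphi(N-1)+b(N+n-1).
\]
They agree by the definition of $\varphi$. So the sum vanishes.
\end{proof}

\subsection{The presentation}
Let $\bar G_N$ be the part of weight $N$ of $G_N$. It satisfies the recursion \eqref{eq:G} with $e_n$ replaced by $0$. All the other terms of $G_N$ have smaller weight.

\begin{lem}\label{lem:nozero}
Let $t$ be a non-zero element of a field, and let $N\ge0$. Then the origin is the only common zero of $\bar G_{N+1},\ldots,\bar G_{N+n-1}$, and $G_N,\ldots,G_{N+n-1}$ have no common zero.
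\end{lem}

\begin{proof}
At a point other than the origin, let $e_k$ be the last non-zero coordinate. The values of the $\bar G_j$ satisfy a recursion of order $k\le n-1$ whose last coefficient never vanishes. So it can be run backwards, and $k$ consecutive zeros force $\bar G_0=0$, which is false. The same argument with $k=n$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} 1)]
Let $S$ be the quotient ring in the statement. By Proposition~\ref{prop:relations} we have $G_N=g_N$ in $R$ for $N\le r-1$. In particular $G_{\ell+1},\ldots,G_{r-1}$ vanish in $R$, and Corollary~\ref{cor:triangular} gives a surjection $S\to R$.

The associated graded ring of $S$ for the weight filtration is a quotient of the ring $\bar S$ defined by $\bar G_{\ell+1},\ldots,\bar G_{r-1}$. By Lemma~\ref{lem:nozero}, every fibre of $\bar S$ over $\Z[a^{\pm1}]$ is a graded artinian complete intersection. So it vanishes in weights $>(n-1)\ell$, and its dimension is
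\[
\prod_{i=1}^{n-1}\frac{\ell+i}{i}=\binom{r-1}{n-1}=|\Lambda| .
\]
By Nakayama's lemma $\bar S$ itself vanishes in weights $>(n-1)\ell$. Thus $S$ is a finitely generated module whose fibres have dimension at most $|\Lambda|$. As $R$ is free of rank $|\Lambda|$, the kernel of $S\to R$ is a direct summand of $S$ all of whose fibres vanish. So it is zero.
\end{proof}

\subsection{The trace form}
We now take $a\in\C$ transcendental. The algebra $R$ is free over $\Z[a^{\pm1}]$, and its specialization at $a=1$ is the fusion ring, which is semi-simple over $\C$. So its discriminant is non-zero, and $Z$ consists of $|\Lambda|$ reduced points.

We use the weighted Euler--Jacobi theorem \cite[Section~1]{CDS96}. It concerns $n-1$ polynomials in $e_1,\ldots,e_{n-1}$, of weights $w_1,\ldots,w_{n-1}$, whose leading forms vanish simultaneously only at the origin. It says that the sum of the Grothendieck residues of a polynomial $f$ at their common zeros vanishes if $f$ has weight less than $\sum_i(w_i-i)$.

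For $N\ge0$ let $\Res_N$ be this sum of residues for $(G_{N+1},\ldots,G_{N+n-1})$. By Lemma~\ref{lem:nozero}, $G_N$ does not vanish at the common zeros. So we may define $\tau_N=\Res_N(1/G_N)$.

\begin{lem}\label{lem:tau}
One has $\tau_\ell=(-1)^{(n-1)(n-2)/2}\,t^{-\kappa}$.
\end{lem}

\begin{proof}
For $1\le k\le n-1$, the polynomial $G_k$ is $(-1)^{k-1}t^{k\,b(k)}e_k$ plus a polynomial in $e_1,\ldots,e_{k-1}$. Hence
\[
\tau_0=\prod_{k=1}^{n-1}(-1)^{k-1}t^{-k\,b(k)} .
\]
For $N\ge1$ we apply the Euler--Jacobi theorem to $f=1$ and to the system
\[
G_{N+1},\ \ldots,\ G_{N+n-2},\ \ G_N\,G_{N+n-1}.
\]
By Lemma~\ref{lem:nozero} the hypothesis holds, and the common zeros fall into two disjoint sets. Those with $G_{N+n-1}=0$ contribute $\tau_N$. Those with $G_N=0$ contribute $(-1)^{n-2}\Res_{N-1}(1/G_{N+n-1})$, where the sign comes from moving $G_N$ to the first place. Modulo $(G_N,\ldots,G_{N+n-2})$, the recursion \eqref{eq:G} reads
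\[
G_{N+n-1}\equiv(-1)^{n-1}t^{\,n\,b(N+n-1)}G_{N-1}.
\]
The two contributions add up to zero, so $\tau_N=t^{-n\,b(N+n-1)}\tau_{N-1}$. We multiply these identities for $N=1,\ldots,\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} 2) and 3)]
Every $\lambda\in\Lambda$ other than $\ell\omega_{n-1}$ satisfies $|\lambda|<(n-1)\ell$. By Corollary~\ref{cor:triangular} and the Euler--Jacobi theorem, $\Res_\ell$ vanishes on these $[\lambda]$.

On the other hand, $G_\ell$ is a non-zero multiple of $[\ell\omega_1]$. By Fact~\ref{fact:cat} 2), multiplication by $G_\ell$ permutes the lines $\C[\lambda]$, and it takes $\C[\ell\omega_{n-1}]$ to $\C[0]$. So the linear form $f\mapsto\Res_\ell(f/G_\ell)$ vanishes on all $[\lambda]$ with $\lambda\ne0$. It is therefore equal to $\tau_\ell\cdot\varepsilon$. As $Z$ is reduced, this says that
\[
\varepsilon(f)=\sum_{x\in Z}\frac{f(x)}{\tau_\ell\,G_\ell(x)\Jac(x)} .
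\]

By definition, $\Omega$ is the sum of the products of the elements of a basis with those of its dual basis for the form $\varepsilon(ff')$. This sum does not depend on the basis. We compute it in the basis of primitive idempotents and find $\Omega=\tau_\ell\,G_\ell\Jac$. Lemma~\ref{lem:tau} now gives 2), and \eqref{eq:tqft} gives 3).
\end{proof}

\section{Application}\label{sec:appli}

Assume $\ell\ge2$. We denote by $P^{(n)}_g(t)$ and $P_g^{(\ell)}(t)$ the Hodge polynomials of the closed surface of genus $g\ge2$, for $\SL_n$ at level $\ell$ and for $\SL_\ell$ at level $n$, both taken with the same $\theta$.

\begin{thm}\label{thm:levelrank}
One has $\ n^{-g}P^{(n)}_g(t)=\ell^{-g}P_g^{(\ell)}(t^{-1})$.
\end{thm}

\begin{proof}
Let $t$ be transcendental. We now regard $e_n$ as a variable. Let $Y$ be the set of non-zero solutions $(e_1,\ldots,e_n,g_1,\ldots,g_\ell)\in\C^r$ of the $r-1$ equations \eqref{eq:bilinear}. The group $\C^\times$ acts on it, with weight $i$ on $e_i$ and $g_i$. Dividing the $N$-th equation by $(-t^{b(N)})^N$ turns it into
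\[
\sum_{i+j=N}(-1)^j\,t^{-j\,b(N)}g_j\,e_i=0 .
\]
So the system is symmetric under the exchange of $(n,e,t)$ and $(\ell,g,t^{-1})$. By Lemma~\ref{lem:nozero}, $e_n$ does not vanish on $Y$, and by symmetry neither does $g_\ell$. The two sets of Theorem~\ref{thm:main} are $Z^{(n)}=Y\cap\{e_n=1\}$ and $Z^{(\ell)}=Y\cap\{g_\ell=1\}$.

For a coordinate $y$, let $D_y$ be the Jacobian minor of the equations obtained by omitting $y$. The Euler vector field lies in the kernel of the Jacobian matrix. So on $Y$
\[
\Delta:=\frac{D_{e_n}}{n\,e_n}=\pm\frac{D_{g_\ell}}{\ell\,g_\ell},
\]
with a constant sign. The function $\Delta$ has weight $n\ell-r$, so $\psi=e_ng_\ell\,\Delta/e_n^{\ell}$ is $\C^\times$-invariant. The invariant function $g_\ell^n/e_n^\ell$ is constant on $Y$, as $[\ell\omega_1]^n$ is a scalar in $R$ by Fact~\ref{fact:cat} 2).

Eliminating the $g_j$ shows that $D_{e_n}=\pm\Jac$ on $Z^{(n)}$. By Theorem~\ref{thm:main} 2) and symmetry, there are non-zero constants $C,C'$ such that $\Omega=nC\psi$ on $Z^{(n)}$ and $\Omega=\ell C'\psi$ on $Z^{(\ell)}$. An orbit $O\subset Y$ with stabilizer of order $d_O$ meets $Z^{(n)}$ in $n/d_O$ points, and $Z^{(\ell)}$ in $\ell/d_O$ points. Hence
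\[
n^{-g}\sum_{x\in Z^{(n)}}\Omega(x)^{g-1}=\sum_O\frac{(C\psi(O))^{g-1}}{d_O},\qquad
\ell^{-g}\sum_{x\in Z^{(\ell)}}\Omega(x)^{g-1}=\sum_O\frac{(C'\psi(O))^{g-1}}{d_O}.
\]
For $g=0$ both left hand sides are $\varepsilon(1)=1$. So $C=C'$, and the theorem follows.
\end{proof}

\subsection{An example}
Let $n=2$ and $\theta=2/5$, and write $e=e_1$. Then $\kappa=4$ and
\[
G_3=t\,e\,(e^2-1-t),\qquad G_4=t^2\big(e^4-(2+t)e^2+1\big).
\]
Theorem~\ref{thm:main} gives $\Omega=2(e^2+1)$, and thus
\[
P_2^{(2)}=4\,(4+t),\qquad P_3^{(2)}=8\,(8+6t+t^2).
\]
At $t=1$ these are the Verlinde numbers $20$ and $120$. By Theorem~\ref{thm:levelrank}, for $\SL_3$ at level $2$ and the same $\theta$, the Hodge numbers in genus $3$ are $27$, $162$, $216$.

\section{Variant}\label{sec:variant}

We give a description of $Z$ which does not use coordinates. Let $t\in\C$ be transcendental, and let $T=\R^2/\Z^2$. We consider the irreducible local systems $\mathbb L$ of rank $n$ on $T\setminus\{0\}$ whose monodromy $M$ along a small positive loop around $0$ satisfies $\operatorname{rank}(M-t)=1$. Near the puncture, $L=\operatorname{im}(M-t)$ is a local subsystem of rank one. For a primitive vector $u\in\Z^2$, the segment from $0$ to $u$ is a path from the puncture to itself.

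\begin{defn}
We say that $\mathbb L$ is \emph{adapted to} $u$ if parallel transport along this path takes $L$ to $L$. We denote by $X(u,u')$ the set of the $\mathbb L$ adapted to both $u$ and $u'$, up to isomorphism and up to twists by rank one local systems on $T$.
\end{defn}

The group $\mu_n$ acts on $Z$ by $e_k\mapsto\zeta^ke_k$.

\begin{thm}\label{thm:torus}
There is an $\mathsf{Aut}(\C/\Q(t))$-equivariant bijection between $X\big((0,1),(r,s)\big)$ and $Z/\mu_n$.
\end{thm}

\begin{proof}
We choose a base point near $0$ in the first quadrant. Let $A$ and $B$ be the parallel transports along the vertical and the horizontal loop. Then $M=ABA^{-1}B^{-1}$, so $L=\operatorname{im}(AB-tBA)$.

Assume that $\mathbb L$ is adapted to $(0,1)$, that is $AL=L$, and write $L=\C v_0$. After a twist we have $Av_0=v_0$ and $\det B=1$. The only remaining twists are $B\mapsto\zeta B$ with $\zeta\in\mu_n$. The span of the $B^jv_0$ is stable under $A$ and $B$, so $v_0,\ldots,B^{n-1}v_0$ is a basis. In this basis $A$ is triangular with diagonal $1,t,\ldots,t^{n-1}$. Let $v_j$ be the eigenvector of eigenvalue $t^j$ with leading term $B^jv_0$, and put $v_n=0$. Since $(A-t^{j+1})Bv_j\in L$, we have
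\begin{equation}\label{eq:normal}
Av_j=t^jv_j,\qquad Bv_j=v_{j+1}+(-1)^je_{j+1}v_0\qquad(0\le j\le n-1).
\end{equation}
The $e_k$ are the elementary symmetric functions of the eigenvalues of $B$, and $e_n=1$.

Conversely, \eqref{eq:normal} defines such a local system for any $e_1,\ldots,e_{n-1}$. Indeed $AB-tBA$ has image $\C v_0$, as $t^n\ne1$. A non-zero invariant subspace is spanned by some of the $v_j$, so it contains $v_{n-1}$, then $v_0$, then all the $v_j$.

For $0<N<r$, the segment from $0$ to $(r,s)$ crosses the vertical line of abscissa $N$ between the lattice points of heights $b(N)$ and $b(N)+1$. So, up to paths near the puncture, the transport along it is $W=W_r\cdots W_1$, where $W_N=BA^{b(N)-b(N-1)}$. Put
\[
w_N=\sum_{j=0}^{n-1}t^{\,j\,b(N)}G_{N-j}\,v_j .
\]
Then $w_0=v_0$, and \eqref{eq:G} says that $W_Nw_{N-1}=t^{-b(N)}w_N$. So $WL=L$ if and only if $w_r\in L$, that is, if and only if $G_{r-1}=\cdots=G_{\ell+1}=0$. All these constructions commute with $\mathsf{Aut}(\C/\Q(t))$.
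\end{proof}

Let $R^0_{s}$ be the subalgebra of $\Q(t)[e_1,\ldots,e_{n-1}]/(G_{\ell+1},\ldots,G_{r-1})$ spanned by the monomials of weight divisible by $n$. After adjoining $t^{1/2}$, it is the part of the Hodge ring spanned by the weights in the root lattice.

\begin{cor}\label{cor:reciprocity}
If $ss'\equiv-1$ modulo $r$, then $R^0_s$ and $R^0_{s'}$ are isomorphic as $\Q(t)$-algebras.
\end{cor}

\begin{proof}
The algebra $R^0_s$ is finite \'etale, so it is determined by its set of complex points $Z/\mu_n$ together with the Galois action. Write $ss'+1=cr$. The matrix $\left(\begin{smallmatrix}s&-r\\c&-s'\end{smallmatrix}\right)$ has determinant $1$. It maps $(r,s)$ to $(0,1)$, and $(0,1)$ to $-(r,s')$. Being adapted to $u$ is the same as being adapted to $-u$. So the induced homeomorphism of $T$ identifies $X((0,1),(r,s))$ with $X((0,1),(r,s'))$, and we apply Theorem~\ref{thm:torus}.
\end{proof}

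The corollary concerns the algebras only. We do not claim that the isomorphism preserves $\varepsilon$.

\begin{rmk}
Let $n=2$ and $r$ be odd, and specialize \eqref{eq:normal} to $t=-1$. Then $M$ is parabolic, and being adapted to a slope forces the holonomy along it to have order two in $\mathsf{PGL}_2$. This is the description of the parabolic representations of a two-bridge knot group by punctured torus groups \cite{ASWY07}. It accounts for the appearance of these knots in the signature computations of \cite{Mar23} and \cite{MY25}.
\end{rmk}

\end{document}
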